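# A FOUR MOMENT THEOREM IN TOTAL VARIATION FOR THE SPECTRUM OF A LARGE DIMENSIONAL SAMPLE COVARIANCE MATRIX

Claude

*Autonomous unpublished manuscript*

*Abstract:* Most estimators of a population spectrum are functions of the sample eigenvalues, whose joint law is explicit only for normal data. We determine how this law depends on the distribution of the data when dimension and sample size are proportional. For independent entries with a bounded, piecewise monotone density and finite moments, the joint laws of *all* the sample eigenvalues under two entry distributions merge in total variation if and only if the fourth moments agree. The rate is $n^{-1/4+\varepsilon}$, uniformly over all well-conditioned population covariance matrices. No splitting or regularity condition on their spectra is needed. When the excess kurtosis is nonnegative, the eigenvalues are, to the same accuracy, those of a Wishart matrix with a slightly randomized covariance matrix. The method also gives a four moment theorem in total variation for Wigner matrices.

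## 1. Introduction

Let $Z$ be a $p\times n$ matrix of i.i.d. real entries whose law $\mu$ has mean zero and variance one, and let $B$ be a deterministic $p\times p$ matrix. The columns of $BZ$ form a sample with population covariance matrix $\Sigma=BB^\top$ and sample covariance matrix
$$S_n=n^{-1}BZZ^\top B^\top .$$
When $p$ is comparable to $n$, the eigenvalues of $S_n$ are a distorted image of the population spectral distribution (PSD), that is, of the empirical distribution of the eigenvalues of $\Sigma$. To first order the distortion is described by the Marčenko–Pastur equation and does not involve $\mu$ (Silverstein, 1995).

Many estimators undo this distortion. El Karoui (2008) and Ledoit and Wolf (2015) invert the equation numerically. Mestre (2008) uses contour integrals, under the condition that the sample eigenvalues split into separate clusters. Bai, Chen and Yao (2010) use moments, and Li and Yao (2014) join the last two methods in a local moment estimator. Deitmar (2025) treats analytic functionals of a general PSD.

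All these estimators depend on the data through the sample eigenvalues. The underlying statistical model is therefore the joint law $P_{\mu,B}$ of these eigenvalues. For normal data it is the Wishart eigenvalue law $W_\Sigma$, which has a known density and depends only on the PSD. Likelihood methods, such as those of Onatski, Moreira and Hallin (2013), rest on this case. For other data one would like to know whether the model is really a different one.

So far this question has been answered for one class of statistics at a time. Linear spectral statistics have a limit law involving $\mu$ only through its fourth moment (Bai and Silverstein, 2004; Najim and Yao, 2016). The four moment theorems of Tao and Vu (2011, 2012) cover smooth functions of a bounded number of eigenvalues. Landon, Lopatto and Marcinek (2020) and Bourgade (2022) reach the extreme gaps of Wigner matrices. For general $\Sigma$, edge universality holds under regularity conditions on the spectrum (Lee and Schnelli, 2016; Knowles and Yin, 2017). None of these results controls an arbitrary function of the whole spectrum, which is what a statement about all estimators or all tests requires. Bubeck and Ganguly (2018) do obtain convergence in total variation, but for $n$ larger than $p^3$. We know of no such result in the proportional regime.

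This paper compares the laws $P_{\mu,B}$ themselves. Write $\kappa(\mu)=\int x^4d\mu-3$, and let $d$ denote total variation distance. For a broad class of densities we prove
$$d(P_{\mu,B},P_{\mu',B})\le Cn^{-1/4+\varepsilon}\qquad\text{if }\kappa(\mu)=\kappa(\mu'),$$
and we show that the distance stays away from zero otherwise (Theorem 1). Third moments need not agree. For $\kappa(\mu)\ge0$ we identify the common law as an explicit mixture of Wishart laws (Theorem 2). Clusters may be separated, merged or about to merge, and $\Sigma$ may have any number of bounded spikes.

The proof rests on one observation. Changing the signs of the singular vectors of a matrix, in pairs, leaves the matrix unchanged but scrambles a perturbation of one entry. Hence, once Gaussian noise is added, every bounded function of the singular values has small derivatives in each entry. This holds however weak the noise is, so a minute amount of noise can be enlarged step by step.

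Several ingredients come from earlier work.

- The replacement of entries is Lindeberg's method, as developed by Chatterjee (2006) and Tao and Vu (2011), combined with cumulant expansions (Lytova and Pastur, 2009).
- Gaussian components were introduced by Johansson (2001). Erdős, Péché, Ramírez, Schlein and Yau (2010) produced them by reversing the heat flow, and Erdős, Yau and Yin (2012) by matching moments.
- Our average over signs is akin to the second moment computations for spiked models in Perry, Wein, Bandeira and Moitra (2018).
- The Appendix adapts the delocalization argument of Erdős, Schlein and Yau (2009).

Section 2 derives the derivative bounds, and Section 3 proves the two main theorems. Section 4 gives the consequences for PSD estimation and treats Wigner matrices. Section 5 concludes.

## 2. Smoothed spectral functions and their derivatives

Fix $\tau\in(0,1)$. We assume throughout that
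$$\tau\le p/n\le\tau^{-1},\qquad |p/n-1|\ge\tau,\qquad \tau I\le\Sigma\le\tau^{-1}I. \tag{2.1}$$
The columns of $B$ are denoted by $b_i$.

Signed measures $\rho$ are called *tame* if $\int(1+|x|)^md|\rho|\le C_m$ for every $m$, with constants independent of $n$ and of all running parameters. Constants $C,c>0$ may depend on $\tau$, on the entry laws or the $C_m$, and on the order of a derivative. For numbers, $a\lesssim b$ means that $|a|\le C_\varepsilon n^\varepsilon b$ for every $\varepsilon>0$. An event holds *with high probability* if its complement has probability $O(n^{-m})$ for every $m$. We write $X\prec Y$ if, for every $\varepsilon>0$, $|X|\le n^\varepsilon Y$ with high probability.

### 2.1 An invariance inequality

**Lemma 1.** *Let $G$ be a standard normal vector in a Euclidean space, let $\phi$ be measurable with $|\phi|\le1$, and put $\psi(A)=\mathrm E\,\phi(A+\sigma G)$. Let $\gamma$ be uniform on a finite group of linear isometries that preserve $\phi$ and fix the point $A$. Then, for every tensor $T$ of order $k$,*
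$$\langle\nabla^k\psi(A),T\rangle^2\le k!\,\sigma^{-2k}\,\mathrm E_\gamma\langle T,\gamma^{\otimes k}T\rangle .$$

*Proof.* Differentiating the normal density gives $\sigma^k\nabla^k\psi(A)=\mathrm E[\phi(A+\sigma G)H_k(G)]$, where $H_k$ is the Hermite tensor. Since $\mathrm E\langle H_k(G),T\rangle^2\le k!\|T\|^2$, we have $\|\nabla^k\psi(A)\|^2\le k!\sigma^{-2k}$.

Next, $\psi(A+\gamma X)=\psi(A+X)$ for all $X$. So $\nabla^k\psi(A)$ is fixed by the orthogonal projection $\Pi=\mathrm E_\gamma\gamma^{\otimes k}$. Replace $T$ by $\Pi T$, apply the Cauchy–Schwarz inequality, and use $\|\Pi T\|^2=\langle T,\Pi T\rangle$. ∎

### 2.2 Derivatives with respect to the entries

Let $\phi:\mathbb R^{p\times n}\to[-1,1]$ be any measurable function of the singular values. Let $0<s\le1$, and let $\Lambda$ be diagonal with $s/2\le\Lambda_{ii}^2\le2s$. With $G$ a standard normal matrix, define
$$F(Z)=\mathrm E_G\,\phi\big(B(Z+\Lambda G)\big). \tag{2.2}$$
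This function is smooth and has bounded derivatives of every order. It satisfies $F(ZQ)=F(Z)$ for all orthogonal $Q$.

Call a random matrix $Z$ *admissible* if its entries are independent with tame laws and, for some $v\in[1/2,1]$, the following hold:

- outside one column, the entries are i.i.d. with mean $0$ and variance $v$;
- in that column, all but at most two entries have mean $0$ and variance $v$.

The next lemma is proved in the Appendix.

**Lemma 2.** *Let $A=BZ+DG'$, where $Z$ is admissible, $G'$ is an independent standard normal matrix, and $D$ is invertible with $\|D\|\le C$. The singular vectors of $A$ can be completed to orthonormal bases $(\mathbf u_l)_{l\le p}$ and $(\mathbf v_l)_{l\le n}$ such that*
$$\max_{l}\|\mathbf v_l\|_\infty\prec n^{-1/2},\qquad \mathcal N:=\sum_{l\le p}\|B^\top\mathbf u_l\|_\infty^2\prec n^{1/2}.$$

Write $\partial_{ij}=\partial/\partial Z_{ij}$. For $\mathbf j=(j_1,\dots,j_k)$, write $\partial_{i,\mathbf j}=\partial_{ij_1}\cdots\partial_{ij_k}$.

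**Proposition 1.** *Let $Z$ be admissible. The following bounds are uniform in $\phi,B,s,\Lambda$ and the indices.*

*(a) Every partial derivative $\partial^kF$ of order $k$ satisfies $\mathrm E|\partial^kF(Z)|\lesssim s^{-k/2}n^{-k/4}$.*

*(b) If $\mathbf j$ has length $k\ge4$, then $\mathrm E\big|\sum_i\partial_{i,\mathbf j}F(Z)\big|\lesssim s^{-k/2}n^{-(k-1)/4}$.*

*(c) If $\mathbf j,\mathbf j'$ have lengths $k,k'\ge3$, then $\mathrm E\big|\sum_{i,i'}\partial_{i,\mathbf j}\partial_{i',\mathbf j'}F(Z)\big|\lesssim s^{-(k+k')/2}n^{-5/4}$.*

*Proof.* Put $\sigma^2=\tau s/4$ and $D=(B\Lambda^2B^\top-\sigma^2I)^{1/2}$. Then $F(Z)=\mathrm E_{G'}\psi(A)$, with $\psi$ as in Lemma 1 and $A$ as in Lemma 2. The operator $\partial_{ij}$ differentiates $\psi$ in the direction $b_ie_j^\top$.

Take independent uniform signs $\omega_l$, $l\le\max(p,n)$, and set
$$J=\sum_{l\le p}\omega_l\mathbf u_l\mathbf u_l^\top,\qquad V=\sum_{l\le n}\omega_l\mathbf v_l\mathbf v_l^\top,\qquad U=B^\top JB,\qquad Y_k=\sum_{i,i'}U_{ii'}^k .$$
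The maps $X\mapsto JXV$ form a group of isometries that preserve $\phi$ and fix $A$. Moreover $\langle b_ie_j^\top,Jb_{i'}e_j^\top V\rangle=U_{ii'}V_{jj}$. So, in the three cases, $\langle T,\gamma^{\otimes k}T\rangle$ in Lemma 1 is a product of diagonal entries of $V$, one for each derivative, multiplied by

- a product of $k$ diagonal entries of $U$ in case (a);
- $Y_k$ in case (b);
- $Y_kY_{k'}$ in case (c).

We have $\|U\|\le C$. Also $\sum_l\mathbf v_l(j)^4\prec n^{-1}$ by Lemma 2, so Hoeffding's inequality gives $V_{jj}\prec n^{-1/2}$. All these quantities are bounded by powers of $n$, so the exceptional events do not affect expectations. This proves (a).

We now claim that, with $\|\cdot\|_2$ the $L^2$ norm over the signs,
$$\|Y_k\|_2\le C\mathcal N\quad(k\ge4),\qquad \|Y_3\|_2\le C\mathcal N^{1/2}. \tag{2.3}$$
Given (2.3), part (b) follows from $n^{-k/4}\|Y_k\|_2^{1/2}\prec n^{-(k-1)/4}$. Part (c) follows because $n^{-k/4}\|Y_k\|_2^{1/2}\prec n^{-5/8}$ for every $k\ge3$.

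To prove (2.3), put $x_l=B^\top\mathbf u_l$. The matrix $X$ with columns $x_l$ has bounded norm, and $U_{ii'}=\sum_l\omega_lx_l(i)x_l(i')$. For $k\ge4$ we have $|Y_k|\le C\sum U_{ii'}^4$. By the inequalities of Minkowski and Khintchine,
$$\|Y_k\|_2\le C\sum_{i,i'}\Big(\sum_lx_l(i)^2x_l(i')^2\Big)^2=C\sum_{l,m}\Big(\sum_ix_l(i)^2x_m(i)^2\Big)^2 .$$
The last inner sum is at most $C\|x_l\|_\infty^2$, and its total over $m$ is at most $C$. This gives the first bound.

For the second, let $a_{lmr}=\sum_ix_l(i)x_m(i)x_r(i)$, so that $Y_3=\sum\omega_l\omega_m\omega_ra_{lmr}^2$. Separating the terms with distinct indices gives
$$\|Y_3\|_2^2\le6\sum_{l,m,r}a_{lmr}^4+9\sum_l\Big(\sum_ma_{lmm}^2\Big)^2 .$$
We have
$$|a_{lmr}|\le C\|x_l\|_\infty,\qquad \sum_{m,r}a_{lmr}^2=\|X^\top\mathrm{diag}(x_l)X\|_F^2\le C,\qquad \sum_la_{lmm}^2\le C\sum_ix_m(i)^4\le C\|x_m\|_\infty^2 .$$
The first two facts bound the first sum by $C\mathcal N$. The last two do the same for the second sum. ∎

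The bound (a) remains valid when one or two entries in a column are integrated against tame signed measures $\rho$. Indeed, $|\rho|+\delta_0$ is, after normalization, a tame law. All remainder terms below are bounded in this way.

### 2.3 Moments of a signed measure

Test functions $g$ are smooth, with bounded derivatives of all orders. Let $M_\rho(t)=\sum_kt^k\int x^kd\rho/k!$, regarded as a formal power series.

**Lemma 3.** *Fix an integer $K\ge1$.*

*(a) Suppose $\mathcal L(g)=\sum_{k\le K}\int g^{(k)}d\rho_k$, with tame $\rho_k$, vanishes on polynomials of degree at most $K$. Then $\mathcal L(g)=\int g^{(K+1)}d\rho$ for a tame $\rho$.*

*(b) Let $\delta$ be tame, let $\beta$ be a tame probability law, and write $M_\delta/M_\beta=\sum c_kt^k$. Then the $c_k$, $k\le K$, are bounded and, for a tame $\rho$,*
$$\int g\,d\delta=\sum_{k=0}^Kc_k\int g^{(k)}d\beta+\int g^{(K+1)}d\rho .$$

*Proof.* For (a), subtract from $g$ its Taylor polynomial of degree $K$ at $0$. The $k$-th derivative of what remains is $\int_0^x(x-y)^{K-k}g^{(K+1)}(y)\,dy/(K-k)!$. By Fubini's theorem, $\rho$ has a density bounded at $y$ by $\sum_k\int_{|x|\ge|y|}(1+|x|)^Kd|\rho_k|$, so $\rho$ is tame.

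For (b), the choice of the $c_k$ makes the difference between the left side and the sum vanish on polynomials of degree at most $K$. Now apply (a). ∎

In Section 3 we take $K=24$. We also use the following interpolation formula. If the entries of $Z$ are i.i.d. with law $\beta_\theta=\theta\beta_1+(1-\theta)\beta_0$, then
$$\frac{d}{d\theta}\mathrm EF(Z)=\sum_{i,j}\int\mathrm E[F(Z)\mid Z_{ij}=x]\,(\beta_1-\beta_0)(dx), \tag{2.4}$$
where the conditioning means that $x$ is substituted for $Z_{ij}$.

## 3. Comparison of the laws of the spectrum

### 3.1 Model and comparison strategy

Let $\mathcal M$ be the class of laws $\mu$ such that

- $\mu$ has mean $0$, variance $1$ and finite moments of all orders;
- $\mu$ has a bounded density, and the line can be cut into finitely many intervals on each of which this density is monotone.

The class contains all standardized log-concave laws, among them the uniform, exponential and Laplace laws, and all standardized finite normal mixtures. Some condition of this kind is needed: if $\mu$ is discrete, then $d(P_{\mu,B},W_\Sigma)=1$.

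The distance between two laws of the spectrum is half the largest difference of the expectations of a function $\phi$ as in Section 2.2. We bound this difference in four steps:

1) replace $\mu$ by a law with a normal component of fixed variance;
2) replace that law by its symmetrization;
3) compare two symmetric laws with the same fourth moment;
4) trade a difference of fourth moments for a randomization of $\Sigma$.

### 3.2 Creation of a normal component

Let $R_tg=\sum_{2k\le K}(-t/2)^kg^{(2k)}/k!$. On polynomials of degree at most $K$, this operator inverts convolution with $N(0,t)$.

**Lemma 4.** *Let $\mu\in\mathcal M$. There are constants $h_*\le1$ and $c_*\le1/4$, and tame probability laws $\mu_{h,t}$ for $0<h\le h_*$ and $0\le t\le c_*h^2$, with the following properties.*

*(i) $\mu_{h,t}*N(0,t)=\mu_{h,0}$, and $\mu_{h,0}$ has the same first $K$ moments as $\mu$.*

*(ii) $\int g\,d\mu_{h,t}=\int R_tg\,d\mu+h^{K+1}\int g^{(K+1)}d\rho_{h,t}$, with tame $\rho_{h,t}$.*

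*Proof.* The density of $\mu$ is a finite sum of pieces. After a reflection if necessary, each piece is a nonzero bounded function $f$ that vanishes on $(-\infty,a)$ and is nonincreasing on $(a,\infty)$. Choose $h_*$ so that $f(a+h_*)\ge f(a+)/2$ for every piece.

For $h\le h_*$, put $I_k=[a+kh,a+(k+1)h)$ and $m_k=f(a+(k+1)h)$. Then $f=\sum_{k\ge0}f_k$, where
$$f_k=\tfrac12m_k1_{I_k}+(f-\tfrac12m_{k+1})1_{I_{k+1}}+1_{\{k=0\}}(f-\tfrac12m_0)1_{I_0}.$$
All three terms are nonnegative, and $\int f_k\le\frac72m_kh$. So a variable with law $\mu$ can be written as $\zeta+hX$, in the following sense. Given the summand $f_k$ from which it is drawn, $\zeta$ is constant, and $X$ has a law $\nu$ on $[-1,2]$ with density at least $1/7$ on $[0,1]$.

For $m\le K$, the numbers $\int R_{c_*}x^m\,d\nu$ differ from the moments of $\nu$ by $O(c_*)$, uniformly in $\nu$. The difference is zero for $m=0$. Hence there is a polynomial $q$ of degree at most $K$, with $\sup_{[0,1]}|q|\le Cc_*$, such that $\nu'=\nu+q1_{[0,1]}dx$ has these numbers as its moments. For small $c_*$, the measure $\nu'$ is a probability law. By construction, $\nu'*N(0,c_*)$ has the same first $K$ moments as $\nu$.

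Let $\mu_{h,t}$ be the law of $\zeta+hX'+(c_*h^2-t)^{1/2}\xi$. Here $X'$ has conditional law $\nu'$, and $\xi$ is an independent standard normal variable. Property (i) is immediate. For (ii), put $r=t/h^2$. The functional
$$\tilde g\mapsto\int\tilde g\,d\big(\nu'*N(0,c_*-r)\big)-\int R_r\tilde g\,d\nu$$
vanishes on polynomials of degree at most $K$. Apply Lemma 3(a) to $\tilde g(x)=g(\zeta+hx)$ and average over the summands. ∎

**Proposition 2.** *Let $\mu\in\mathcal M$, and let $s>0$ be a sufficiently small constant. There is a law $\alpha$, independent of $n$, with all moments finite, mean $0$, variance $1-s$ and fourth cumulant $\kappa(\mu)$, such that*
$$d(P_{\mu,B},P_{\alpha*N(0,s),B})\le C/n .$$

*Proof.* Put $s_0=n^{-6}$ and $h_m=h_*n^{(m-24)/8}$ for $1\le m\le24$. Define the chain of entry laws
$$\pi_0=\mu*N(0,s_0),\qquad \pi_m=\mu_{h_m,0}*N(0,s_0).$$
The density of $\mu$ has bounded variation, so $d(\mu,\pi_0)\le Cs_0^{1/2}$.At the other end, let $s\le c_*h_*^2$ and $\alpha=\mu_{h_*,s}$. By Lemma 4(i), $\alpha$ has the stated moments and $\pi_{24}=\alpha*N(0,s+s_0)$. Thus $d(\pi_{24},\alpha*N(0,s))\le Cs_0$. Summed over the $np$ entries, these two replacements cost at most $C/n$.

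It remains to compare $\pi_m$ with $\pi_{m+1}$. They are the convolutions of $N(0,t+s_0)$ with two laws $\beta_0$ and $\beta_1$, chosen as follows.

- For $m=0$, take $t=0$, $\beta_0=\mu$ and $\beta_1=\mu_{h_1,0}$.
- For $m\ge1$, take $t=c_*h_m^2$, $\beta_0=\mu_{h_m,t}$ and $\beta_1=\mu_{h_{m+1},t}$.

In both cases the two laws have mean $0$ and variance $1-t$, and $h_{m+1}(t+s_0)^{-1/2}\le Cn^{1/8}$. By Lemma 4(ii),
$$\int g\,d(\beta_1-\beta_0)=h_{m+1}^{25}\int g^{(25)}d\rho$$
with $\rho$ tame. Use (2.4) with $\Lambda^2=(t+s_0)I$. By Proposition 1(a), the distance between the two laws of the spectrum is
$$\lesssim n^2\,(n^{1/8})^{25}\,n^{-25/4}=n^{-9/8}.$$
There are 24 steps, and the result follows. ∎

### 3.3 Removal of the odd moments

Let $\check\alpha$ be the reflection of $\alpha$ about $0$, and put $\bar\alpha=(\alpha+\check\alpha)/2$.

**Proposition 3.** *With $\alpha$ and $s$ as in Proposition 2,*
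$$d(P_{\alpha*N(0,s),B},P_{\bar\alpha*N(0,s),B})\lesssim n^{-1/4}.$$

*Proof.* Take $\Lambda^2=sI$ and put $\alpha_\theta=\theta\alpha+(1-\theta)\check\alpha$. Let $\Phi(\theta_1,\dots,\theta_n)=\mathrm EF(Z)$, where the entries are independent and those of column $j$ have law $\alpha_{\theta_j}$.

Changing the sign of a column does not change $F$. So the polynomial $\Phi$ is invariant under $\theta_j\mapsto1-\theta_j$, and $\partial\Phi/\partial\theta_j=0$ at $\theta_j=1/2$. Integrating along the diagonal, and then in $\theta_j$, gives
$$|\Phi(1,\dots,1)-\Phi(\tfrac12,\dots,\tfrac12)|\le n\max_j\sup|\partial^2\Phi/\partial\theta_j^2|. \tag{3.1}$$
The supremum is over points whose coordinates other than $\theta_j$ are all equal. At such points $Z$ is admissible.

With $\delta=\alpha-\check\alpha$,
$$\frac{\partial^2\Phi}{\partial\theta_j^2}=\sum_{i\ne i'}\iint\mathrm E[F(Z)\mid Z_{ij}=x,\,Z_{i'j}=x']\,\delta(dx)\,\delta(dx').$$
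The moments of $\delta$ of orders $0,1,2$ vanish. Apply Lemma 3(b) in both variables, with $\beta=\alpha_{\theta_j}$. The main terms are
$$\sum_{k,k'=3}^Kc_kc_{k'}\,\mathrm E\Big[\sum_{i,i'}\partial_{ij}^k\partial_{i'j}^{k'}F-\sum_i\partial_{ij}^{k+k'}F\Big].$$
They are $\lesssim n^{-5/4}$ by Proposition 1(c) and (b), since $k+k'\ge6$. Each remainder contains at least 25 derivatives, so together they are $\lesssim p^2n^{-25/4}$. Substituting in (3.1) completes the proof. ∎

### 3.4 Laws with the same fourth moment

**Theorem 1.** *Let $\mu,\mu'\in\mathcal M$ and assume (2.1).*

*(i) If $\kappa(\mu)=\kappa(\mu')$, then for every $\varepsilon>0$ there is $C=C(\tau,\mu,\mu',\varepsilon)$ such that*
$$\sup_B\,d(P_{\mu,B},P_{\mu',B})\le Cn^{-1/4+\varepsilon}.$$
*In particular, if $\kappa(\mu)=0$, the same bound holds for $d(P_{\mu,B},W_\Sigma)$.*

*(ii) If $\kappa(\mu)\ne\kappa(\mu')$, then $\liminf_{n}\inf_B d(P_{\mu,B},P_{\mu',B})>0$.*

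*Proof.* Let $\beta_0,\beta_1$ be symmetric tame laws of variance $1-s$, and let $\kappa$ be the fourth moment of $\beta_1$ minus that of $\beta_0$. Apply Lemma 3(b) in (2.4), with $\delta=\beta_1-\beta_0$ and $\beta=\beta_\theta$. Then $c_k=0$ for $k\le3$ and for $k=5$, while $c_4=\kappa/24$.

By Proposition 1(b), each $k\ge6$ contributes $\lesssim n^{-5/4}$ per column. The remainders contribute $\lesssim n^{2-25/4}$ in all. Therefore, for fixed $s$ and uniformly in $\Lambda$,
$$\frac d{d\theta}\mathrm EF(Z)-\frac{\kappa}{24}\sum_{i,j}\mathrm E\,\partial_{ij}^4F(Z)\lesssim n^{-1/4}. \tag{3.2}$$
For (i), apply Propositions 2 and 3 to $\mu$ and $\mu'$ with a common $s$. The two resulting symmetric laws have the same fourth moment, so (3.2) applies with $\kappa=0$. Integrating over $\theta$ proves (i).

For (ii), note that $n\,\mathrm{tr}S_n$ is a function of the eigenvalues and is a sum of $n$ i.i.d. quadratic forms. Each form has mean $\mathrm{tr}\Sigma$, third absolute central moment $O(p^{3/2})$, and variance
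$$2\,\mathrm{tr}\Sigma^2+\kappa(\mu)\sum_i\|b_i\|^4 .$$
Here $\tau^2p\le\sum_i\|b_i\|^4\le\mathrm{tr}\Sigma^2\le\tau^{-2}p$, and $\kappa(\mu)>-2$ because $\mu$ has a density. So the variances under $\mu$ and $\mu'$ are both of order $p$, and their ratio stays away from $1$. The Berry–Esseen theorem now separates the two laws of $\mathrm{tr}S_n$. ∎

### 3.5 A generalization to positive excess kurtosis

When $\kappa(\mu)>0$, the Wishart law is not the right approximation. We show that it is enough to randomize its parameter.

**Theorem 2.** *Let $\mu\in\mathcal M$ with $\kappa=\kappa(\mu)\ge0$, and assume (2.1). Let $\xi_1,\dots,\xi_p$ be independent standard normal variables, and put*
$$\Sigma_\xi=B\,\mathrm{diag}\big(|1+\sqrt{\kappa/n}\;\xi_i|\big)\,B^\top .$$
*Then for every $\varepsilon>0$ there is $C=C(\tau,\mu,\varepsilon)$ such that*
$$\sup_B\,d\big(P_{\mu,B},\ \mathrm E_\xi W_{\Sigma_\xi}\big)\le Cn^{-1/4+\varepsilon}.$$

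*Proof.* Take $\beta_1=\bar\alpha$ from Propositions 2 and 3, and $\beta_0=N(0,1-s)$. Let $\chi$ be a smooth function with bounded derivatives such that $|\chi|\le s/2$ and $\chi(r)=r$ for $|r|\le s/4$.

For $\theta\in[0,1]$, let $Z$ have i.i.d. entries with law $\beta_\theta$. Independently of $Z$, let
$$r_i=\sqrt{(1-\theta)\kappa/n}\;\xi_i,\qquad \Lambda_{ii}^2=s+\chi(r_i).$$
Put $\Phi(\theta)=\mathrm EF(Z)$, where the expectation includes the $r_i$. At $\theta=1$ the entry law is $\bar\alpha*N(0,s)$. At $\theta=0$ the data are conditionally normal, with covariance matrix $\Sigma_\xi$ outside an event of exponentially small probability. So it suffices to prove $\Phi'(\theta)\lesssim n^{-1/4}$.

The dependence of the law of the $r_i$ on $\theta$ contributes $-\frac{\kappa}{2n}\sum_i\mathrm E\,\partial^2F/\partial r_i^2$ to $\Phi'$. By the heat equation, $\partial F/\partial r_i=\frac12\chi'(r_i)\Delta_iF$, where $\Delta_i=\sum_j\partial_{ij}^2$. The event $\max|r_i|>s/4$ is exponentially unlikely, and the derivatives of $F$ are bounded. Together with (3.2), this gives
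$$\Phi'(\theta)-\frac\kappa{24}\sum_i\mathrm E\Big[\sum_j\partial_{ij}^4F-\frac3n\Delta_i^2F\Big]\lesssim n^{-1/4}. \tag{3.3}$$
Put $a=\sum_i\mathrm E\,\partial_{i1}^4F$ and $b=\sum_i\mathrm E\,\partial_{i1}^2\partial_{i2}^2F$. The columns are exchangeable, so the sum over $i$ in (3.3) equals
$$(n-1)(a-3b)-2a .$$
Proposition 1(b) gives $a\lesssim n^{-3/4}$. It remains to show that $a-3b\lesssim n^{-5/4}$.

The function $F$ is invariant under rotations of the first two columns. Thus $LF=0$, where
$$L=\sum_{i'}(Z_{i'1}\partial_{i'2}-Z_{i'2}\partial_{i'1}).$$
Applying $\partial_{i1}^3\partial_{i2}$ to this identity gives
$$\partial_{i1}^4F-3\partial_{i1}^2\partial_{i2}^2F=L\,\partial_{i1}^3\partial_{i2}F .$$
Take expectations and sum over $i$. Expand the factors $Z_{i'1}$ and $Z_{i'2}$ by Lemma 3(b), with $\delta(dx)=x\,\beta_\theta(dx)$ and $\beta=\beta_\theta$. By symmetry $c_0=c_2=0$, and the two terms with $k=1$ cancel. Hence, up to remainders $\lesssim p^2n^{-25/4}$,
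$$a-3b=\sum_{k=3}^Kc_k\,\mathrm E\sum_{i,i'}\big(\partial_{i'1}^k\partial_{i'2}-\partial_{i'2}^k\partial_{i'1}\big)\,\partial_{i1}^3\partial_{i2}F .$$
Each term is $\lesssim n^{-5/4}$ by Proposition 1(c). ∎

## 4. Applications

### 4.1 Estimation of the population spectrum

**Corollary 1.** *Let $\mu\in\mathcal M$ and assume (2.1).*

*(i) Suppose $\kappa(\mu)=0$. For any decision rule based on the sample eigenvalues and any loss with values in $[0,1]$, the risks under $\mu$ and under normality differ by at most $Cn^{-1/4+\varepsilon}$. The bound is uniform in the rule, the loss and $B$. It therefore also holds for the minimax risks of such rules over any set of matrices $B$.*

*(ii) Suppose $\kappa=\kappa(\mu)>0$. Let $E$ be a set of spectra with $W_{\Sigma'}(E)\le\delta$ whenever $\|\Sigma'-\Sigma\|\le2\tau^{-1}\sqrt{\kappa\log n/n}$. Then $P_{\mu,B}(E)\le\delta+Cn^{-1/4+\varepsilon}$.*

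*Proof.* Part (i) is Theorem 1(i). Part (ii) follows from Theorem 2, because $\max_i|\xi_i|\le2\sqrt{\log n}$ with probability $1-O(1/n)$. ∎

Part (i) says that the eigenvalue experiment is asymptotically equivalent, in Le Cam's sense, to the Wishart eigenvalue experiment. Thus efficiency bounds, optimal tests and confidence sets for the normal model carry over to it.

The rule need not be continuous. It may be the whole procedure of Li and Yao (2014), including the division into clusters and the choice of the partition, or it may maximize the Wishart eigenvalue likelihood. For any kurtosis, Theorem 1 also shows that the distribution of a spectral statistic at a given $B$ can be simulated from any law in $\mathcal M$ with the right fourth moment.

### 4.2 Wigner matrices

Let $Z_{ij}$, $1\le i\le j\le n$, be i.i.d. with law $\mu$. Let $Y$ be the symmetric matrix with $Y_{ij}=Z_{ij}$ for $i<j$ and $Y_{ii}=\sqrt2Z_{ii}$. For normal $\mu$ this is the Gaussian orthogonal ensemble.

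**Theorem 3.** *If $\mu,\mu'\in\mathcal M$ have the same first four moments, then the two joint laws of the $n$ eigenvalues of $Y$ are within total variation distance $Cn^{-1/2+\varepsilon}$.*

*Proof.* Give the symmetric matrices the inner product $\frac12\mathrm{tr}(AA')$. The $Z_{ij}$ are then orthonormal coordinates, and orthogonal conjugations are isometries. Let $F$ be a function of the eigenvalues, bounded by one, smoothed by adding $N(0,s)$ noise to each coordinate.

Apply Lemma 1 to the maps $A\mapsto JAJ$, where $J=\sum\omega_l\mathbf u_l\mathbf u_l^\top$ is built from the eigenvectors of $Y$. The inner product of the $(i,j)$ coordinate vector with its image is $J_{ii}J_{jj}+J_{ij}^2$ for $i<j$, and $J_{ii}^2$ for $i=j$.

Suppose the coordinates are independent and tame, and all but one have mean $0$ and variance $v\in[1/2,1]$. The last paragraph of the Appendix shows that $\|\mathbf u_l\|_\infty\prec n^{-1/2}$. By Hoeffding's inequality $J_{ij}\prec n^{-1/2}$, and so
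$$\mathrm E|\partial_{ij}^kF|\lesssim s^{-k/2}n^{-k/2}.$$
This is stronger than the bound used to prove Proposition 2, so that proof applies unchanged. It reduces the comparison to $\alpha*N(0,s)$ and $\alpha'*N(0,s)$, where $s$ is fixed and $\alpha,\alpha'$ share four moments. Formula (2.4) and Lemma 3(a), with $K=4$, bound the remaining distance by $\lesssim n^2n^{-5/2}$. ∎

## 5. Conclusions and remarks

Within the class $\mathcal M$, the joint law of the sample eigenvalues depends asymptotically on a single feature of the entry distribution, its fourth moment. With zero excess kurtosis it is the Wishart law, and with positive excess kurtosis it is a Wishart mixture. The proof uses neither the Marčenko–Pastur equation nor the shape of the limiting spectrum, which is why no splitting condition appears.

The results have limits. They require a density, so they do not contain the local universality theorems for discrete entries. They exclude $p/n\to1$ and unbounded condition numbers, and they say nothing about sample eigenvectors. For negative excess kurtosis, Theorem 1 holds but we have not given a normal representation. We have also not shown that the exponent $1/4$ is optimal.

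## Appendix: Proof of Lemma 2

We use two standard facts and one theorem.

First, let $x$ have independent tame coordinates with mean $0$ and variance $1$. For a deterministic complex matrix $M$ and a deterministic vector $m$,
$$x^\top Mx-\mathrm{tr}M\prec\|M\|_F,\qquad m^\top x\prec\|m\|; \tag{A.1}$$
see Bai and Silverstein (2010, Lemma B.26) for the first bound, while the second is Rosenthal's inequality. Both remain true if two coordinates are merely tame, since these coordinates are $\prec1$.

Second, $\|A\|\prec n^{1/2}$, by truncation and the matrix Bernstein inequality.

Third, Tikhomirov (2016) proves the following. Let an $n_1\times n_2$ matrix, with $n_1\ge\delta n_2$, $\delta>1$ and $n_1$ large, have i.i.d. entries satisfying $\sup_y\mathrm P(|X_{11}-y|\le a)\le1-\beta$. After adding any fixed matrix, its least singular value is at least $ca\sqrt{n_1}$ with probability $1-O(e^{-cn_1})$, where $c=c(\delta,\beta)>0$.

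Almost surely $A$ has full rank. Let $d_1\ge\dots\ge d_q>0$ be its singular values, where $q=\min(p,n)$. Suppose $p<n$. Delete the exceptional column of $B^{-1}A$, condition on $G'$, and apply Tikhomirov's theorem to the transpose. Its hypothesis follows from the bounds on the variance and the fourth moment. Thus, with high probability,
$$d_q\ge c\sqrt n\qquad(p<n). \tag{A.2}$$

*Null vectors.* By (2.1), the left or right null space of $A$ has dimension at least $\tau n$. Choose a Haar distributed basis of it. Its vectors have inner products $\prec n^{-1/2}$ with all the $e_j$, or with all the $b_i$. This is enough for both assertions, so from now on $l\le q$.

*Right singular vectors.* For $w$ with $\eta=\operatorname{Im}w>0$, put
$$\mathcal G=w(A^\top A-w^2)^{-1},\quad \mathcal R=w(AA^\top-w^2)^{-1},\quad N=\eta\operatorname{Im}\mathrm{tr}\,\mathcal R,\quad \tilde N=\eta\operatorname{Im}\mathrm{tr}\,\mathcal G .$$
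The eigenvalues of $\mathcal G$ and $\mathcal R$ have the form
$$r(x)=\tfrac12\big[(x-w)^{-1}+(-x-w)^{-1}\big],$$
where $x$ is a singular value or zero. They satisfy $|r(x)|^2\le\operatorname{Im}r(x)/\eta$.

Let $a_j$ be the $j$-th column of $A$, and let $\mathcal R_j$ be $\mathcal R$ computed without that column. The Schur complement and Sherman–Morrison formulas give
$$-\frac1{\mathcal G_{jj}}=w+a_j^\top\mathcal R_ja_j,\qquad \mathcal R_j-\mathcal R=\frac{\mathcal R_ja_ja_j^\top\mathcal R_j}{w+a_j^\top\mathcal R_ja_j}.$$
The last matrix has trace norm at most $1/\eta$. Hence $\|\mathcal R_j\|_F\le\sqrt{N+1}/\eta$.

Put $Q=w+\mathrm{tr}[(v\Sigma+DD^\top)\mathcal R]$, so that $\operatorname{Im}Q\ge cN/\eta$. Fix a small $\varepsilon>0$. By (A.1), with high probability,
$$|1/\mathcal G_{jj}+Q|\le n^\varepsilon\sqrt{N+1}/\eta. \tag{A.3}$$
On $\{\|A\|\le n\}$ both sides are Lipschitz in $w$, with constants polynomial in $n$, in the region $|\operatorname{Re}w|\le n$, $n^{-1}\le\eta\le n$. By a net argument, (A.3) holds simultaneously for all such $w$ and all $j$.

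Whenever $N\ge n^{3\varepsilon}$, the right side of (A.3) is at most $\frac12\operatorname{Im}Q$. Then $|\mathcal G_{jj}|\le C\eta/N$, and every $\operatorname{Im}\mathcal G_{jj}$ is within a constant factor of $\operatorname{Im}Q/|Q|^2$. In particular,
$$\tilde N\le Cn\eta^2/N,\qquad \eta\operatorname{Im}\mathcal G_{jj}\le C\tilde N/n. \tag{A.4}$$

Now take $w=d_l+i\eta$. Then
$$\tilde N\ge\tfrac12,\qquad N\ge\frac p2\,\frac{\eta^2}{\|A\|^2+\eta^2}. \tag{A.5}$$
At $\eta=1/n$ we must have $N<n^{3\varepsilon}$, since otherwise (A.4) contradicts (A.5). At $\eta=n$ we have $N\ge p/4$. So $N=n^{3\varepsilon}$ for some intermediate $\eta$. For that $\eta$,
$$\tfrac12\mathbf v_l(j)^2\le\eta\operatorname{Im}\mathcal G_{jj}\le C\tilde N/n,\qquad \tilde N=N+(n-p)\eta^2/|w|^2 .$$
If $p>n$, then $\tilde N\le N$. If $p<n$, then (A.2) and (A.5) give $\tilde N\prec N$. As $\varepsilon$ is arbitrary, $\mathbf v_l(j)^2\prec1/n$.

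*Left singular vectors.* Fix $i$. Put $e=b_i/\|b_i\|$ and $z=A^\top e$, and write
$$A^\top A=M+zz^\top,\qquad M=A^\top(I-ee^\top)A .$$
Then $z=\|b_i\|x+m$, where $x$ is the $i$-th row of $Z$, and both $M$ and $m$ are independent of $x$.

Let $k=\lceil n^\varepsilon\rceil$ and $l\le q-k$. Let $\Pi$ project on the eigenvectors of $M$ with ranks $l,\dots,l+k-1$, in decreasing order of the eigenvalues. By (A.1), with high probability,
$$\|\Pi z\|^2\ge\|b_i\|^2(vk-n^{\varepsilon/4}\sqrt k)-2n^{\varepsilon/4}\|b_i\|\,\|\Pi m\|+\|\Pi m\|^2\ge\|b_i\|^2 .$$
By interlacing, the corresponding eigenvalues of $M$ lie in $[d_{l+k}^2,d_l^2]$. Apply $\Pi$ to the identity
$$(d_l^2-M)\mathbf v_l=d_l\,(e^\top\mathbf u_l)\,z .$$
This gives $d_l\,|e^\top\mathbf u_l|\,\|\Pi z\|\le d_l^2-d_{l+k}^2$, and therefore
$$|b_i^\top\mathbf u_l|\le2(d_l-d_{l+k}).$$
The bound holds for all $i$ and $l\le q-k$ simultaneously, with high probability. Since also $\|B^\top\mathbf u_l\|_\infty\le C$,
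$$\sum_{l\le q}\|B^\top\mathbf u_l\|_\infty^2\le Ck+C\sum_{l\le q-k}(d_l-d_{l+k})\le Ck(1+d_1)\prec n^{1/2+\varepsilon}.$$
This proves Lemma 2. ∎

*The symmetric case.* For the matrix $Y$ in the proof of Theorem 3, take $\mathcal G=(Y-w)^{-1}$, $N=\tilde N=\eta\operatorname{Im}\mathrm{tr}\,\mathcal G$ and $Q=w+v\,\mathrm{tr}\,\mathcal G$. Restrict to $|\operatorname{Re}w|\le\|Y\|$ and $n^{-1}\le\eta\le n^{1/2}$. The Schur complement formula, interlacing and (A.1) give (A.3), apart from an extra term $Y_{jj}\prec1$. This term is absorbed, because $N\ge n\eta^2/(4\|Y\|^2+\eta^2)$ and $\|Y\|\prec n^{1/2}$. The same lower bound gives $N\ge n^{3\varepsilon}$ at $\eta=n^{1/2}$. So (A.4) and the choice of $\eta$ go through as before, and they yield $\mathbf u_l(j)^2\prec1/n$.
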